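\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\TOP}{\mathrm{TOP}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\sign}{sign}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title{Stable smoothing for topological isotopy of surfaces in 4-manifolds}
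\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that topologically isotopic smooth surfaces in a smooth oriented 4-manifold become smoothly isotopic after connected sum with copies of $S^2\times S^2$, with no hypothesis on the surfaces or on the fundamental group. This adds uniqueness to the stable smoothing theorem of Cha and Kim, and answers a question of Galvin, Orson and Powell. The main tool is a sum-stable smoothing theory which produces isotopies instead of pseudo-isotopies. As another application, we show that the corresponding statements for embedded 3-manifolds and for diffeomorphisms are false. The latter answers a question of Orson, Powell and Randal-Williams.
\end{abstract}

\maketitle

\section{Introduction and main results}

Much of the difference between the smooth and topological categories in dimension four disappears after connected sum with enough copies of $S^2\times S^2$. What survives comes from Rokhlin's theorem, through the Kirby--Siebenmann obstruction, and whether this is visible depends on the objects being classified. For embedded surfaces the problem has two halves. Does every topological surface have a smoothing in some stabilization? If so, is the smoothing stably unique?

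Cha and Kim answered the first question affirmatively \cite[Theorem~D]{CK1}, as a consequence of their light bulb smoothing theorem. In this paper we answer the second. The outcome is that the two categories agree stably for all surfaces.

\begin{corollaryalpha}\label{cor:bijection}
Let $M$ be a smooth 4-manifold and $R$ a surface. Fix a smooth embedding $\partial R\hookrightarrow\partial M$, and consider embeddings of $R$ which extend it. Then the natural map
\[
\varinjlim_k\,
\frac{\left\{\begin{tabular}{@{}c@{}}smooth embeddings\\ $R\hookrightarrow M\#k(S^2\times S^2)$\end{tabular}\right\}}{\text{smooth isotopy}}
\;\longrightarrow\;
\varinjlim_k\,
\frac{\left\{\begin{tabular}{@{}c@{}}topological embeddings\\ $R\hookrightarrow M\#k(S^2\times S^2)$\end{tabular}\right\}}{\text{topological isotopy}}
\]
is a bijection.
\end{corollaryalpha}

We will also see that two is the largest dimension of a submanifold for which stable uniqueness holds in general.

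We use the following conventions. Unless we say otherwise, 4-manifolds are compact, connected and oriented. Surfaces are compact, but may be disconnected or nonorientable. Embeddings are proper, and topological embeddings and their isotopies are locally flat. Embeddings and homeomorphisms are smooth near the boundary. Isotopies are rel boundary, and by uniqueness of collars we take them to be stationary near the boundary. Corners are rounded without comment. Homology and cohomology have $\Z/2$ coefficients unless others are displayed.

\subsection{Stable smoothing for isotopy of surfaces}

Our main result is the injectivity in Corollary~\ref{cor:bijection}.

\begin{theoremalpha}[Stable uniqueness of smoothings]\label{thm:surfaces}
If two smooth embeddings of a surface in a smooth 4-manifold $M$ are topologically isotopic, then they are smoothly isotopic in $M\#k(S^2\times S^2)$ for some $k$.
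\end{theoremalpha}

The connected sum is formed at any point away from the two surfaces. Stabilization cannot be omitted (see for instance \cite{AKMR}), and our proof gives no bound on $k$.

Theorem~\ref{thm:surfaces} answers \cite[Question~1.1]{GOP}. Galvin proved it for simply connected $M$ \cite[Theorem~1.2]{Gal}. Galvin, Orson and Powell \cite[Theorem~A]{GOP} proved it in two further cases. In the first, each component of the surface has zero mod~2 intersection with every class in $H_2(M)$. In the second, $\pi_1(M)$ satisfies certain $L$-theoretic and $K$-theoretic conditions, which hold for free products of knot groups. These results leave out, for example, $\pt\times S^2\subset T^2\times S^2$. In another direction, Cha and Kim showed that no stabilization is needed for a connected surface with a geometric dual in $\partial M$ \cite{CK2}. By contrast with Theorem~\ref{thm:surfaces}, Galvin and Kasprowski constructed surfaces which are related by a homeomorphism, but not by a diffeomorphism of any stabilization \cite{GK}.

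The proof has two new ingredients. The first is to keep track of an obstruction $\kappa\in H^2(R,\partial R)$ to smoothing the given isotopy \emph{near the surface}. The papers \cite{Gal,GOP} work with the Casson--Sullivan invariant of the resulting homeomorphism of exteriors. This is the coboundary of $\kappa$, and it loses information exactly when some nonempty union of components of the surface is essential mod~2. We show that $\kappa$ itself can always be killed, by the local modification near meridians that those papers introduce. The second ingredient is Theorem~\ref{thm:homeo} below.

\subsection{Smoothing homeomorphisms in a stabilization}

A homeomorphism $h\colon M\to N$ of smooth 4-manifolds has a Casson--Sullivan invariant $\cs(h)\in H^3(M,\partial M)$. A topological isotopy or pseudo-isotopy $F$ between diffeomorphisms of $M$ has an invariant $\KS(F)\in H^2(M,\partial M)$, studied by Orson, Powell and Randal-Williams \cite{OPRW}. We recall both in Section~\ref{sec:obstructions}. In the next statement, $h$ is assumed to be smooth on the ball used for the connected sum, and isotopies are stationary on a ball.

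\begin{theoremalpha}[Stable smoothing for homeomorphisms]\label{thm:homeo}
Let $M$ and $N$ be smooth 4-manifolds.
\begin{enumerate}
\item A homeomorphism $h\colon M\to N$ has $\cs(h)=0$ if and only if, for some $k$, the map $h\#\id\colon M\#k(S^2\times S^2)\to N\#k(S^2\times S^2)$ is topologically isotopic to a diffeomorphism.
\item For every $x\in H^2(M,\partial M)$ there are $k$ and a topological isotopy $F$ of $M\#k(S^2\times S^2)$, from the identity to a diffeomorphism, with $\KS(F)=x$.
\end{enumerate}
\end{theoremalpha}

With ``pseudo-isotopy'' in place of ``isotopy,'' part~(1) is due to Freedman and Quinn \cite[8.6]{FQ} (see \cite{Gal} and \cite[Section~2.1]{GOP}), and part~(2) is \cite[Theorem~F]{OPRW}. In dimension four, the theorem of Perron and Quinn turns pseudo-isotopies into isotopies only for simply connected manifolds. We avoid this restriction by smoothing one handle at a time, following the scheme of Kirby and Siebenmann \cite{KS}. After stabilization, each handle lies in a compact simply connected smooth submanifold, and we apply the Perron--Quinn theorem there.

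\subsection{Applications to 3-manifolds and diffeomorphisms}

Theorem~\ref{thm:homeo} also shows that Theorem~\ref{thm:surfaces} is sharp. Let $Y=S^1\times\pt\times S^2\subset T^2\times S^2$.

\begin{theoremalpha}\label{thm:counterexample}
For some $k$, there are a diffeomorphism $f$ of $X=(T^2\times S^2)\#k(S^2\times S^2)$ and a ball $B\subset X\setminus Y$ such that $f$ is topologically isotopic to the identity rel $B$, and the following hold.
\begin{enumerate}
\item The submanifolds $Y$ and $f(Y)$ are not smoothly isotopic in $X\#l(S^2\times S^2)$ for any $l$, where the sum is formed in $B$.
\item The diffeomorphism $f$ is not stably smoothly isotopic to the identity.
\end{enumerate}
\end{theoremalpha}

Part~(2) answers \cite[Question~1.1]{OPRW} in the negative. That paper constructs, on different manifolds, diffeomorphisms which are topologically \emph{pseudo-isotopic} to the identity but not stably smoothly so. Its authors suggest that the examples might be improved if one could pass from pseudo-isotopies to isotopies. Our $f$ is a 4-dimensional counterpart of the exotic mapping classes of high-dimensional tori \cite{HS,Hat}.

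The paper is organized as follows. Section~\ref{sec:obstructions} sets up the obstructions and states the results that we quote. Section~\ref{sec:handles} smooths a single handle, and Section~\ref{sec:local} constructs the local isotopy which changes $\kappa$. We prove Theorem~\ref{thm:homeo} in Section~\ref{sec:homeo}, Theorem~\ref{thm:surfaces} and Corollary~\ref{cor:bijection} in Section~\ref{sec:surfaces}, and Theorem~\ref{thm:counterexample} in Section~\ref{sec:counterexample}.

\section{Stabilization and smoothing obstructions}\label{sec:obstructions}

\subsection{Stabilization at the boundary}

It is convenient to stabilize at a base point $p\in\partial M$. Let $W_k$ be $\#k(S^2\times S^2)$ with an open ball removed, and let $M_k=M\natural W_k$ be the boundary connected sum at $p$. It is diffeomorphic to $M\#k(S^2\times S^2)$, and we give it a base point in $\partial W_k$. A homeomorphism $h\colon M\to N$ extends by the identity to $h_k\colon M_k\to N_k$, where $N$ is based at $h(p)$. Isotopies extend in the same way. For $i=2,3$ we have
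\[
H^i(M_k,\partial M_k)=H^i(M,\partial M)\oplus H^i(W_k,\partial W_k),
\]
and we regard the first summand as a subgroup. When the value of $k$ is irrelevant, we keep the same names for maps and isotopies after stabilizing.

Removing an open ball from $M$ does not change $H^i(M,\partial M)$ for $i=2,3$. So it suffices to prove Theorem~\ref{thm:homeo} for manifolds with a base point in the boundary, stabilized as above.

A \emph{domain} in $M$ is a compact connected smooth codimension zero submanifold $V$ which contains a neighborhood of $p$. Its \emph{complement} is $Z=M\setminus(V\setminus\partial V)$. Note that $Z\supset\partial M$ and $H^*(M,Z)=H^*(V,\partial V)$. The stabilization $V_k$ is a domain in $M_k$, and we denote its complement by $Z$ too. The groups $H^2(Z,\partial M)$ and $H^3(M,Z)$ are unchanged by stabilization.

\subsection{Obstructions for homeomorphisms and isotopies}

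All the closed subsets below will be polyhedra up to homeomorphism. Let $E$ be a topological manifold with a smooth structure $\sigma$ near a closed subset $C$. Near $C$, the structure $\sigma$ lifts the stable tangent microbundle $E\to B\TOP$ to $BO$. The fiber $\TOP/O$ is 2-connected, and $\pi_3(\TOP/O)=\Z/2$ \cite[Essay~V]{KS}. The primary obstruction to extending the lift is the Kirby--Siebenmann class $\ks(E,C;\sigma)\in H^4(E,C)$. Likewise, two smooth structures on $E$ which agree near $C$ have a primary difference class in $H^3(E,C)$.

Suppose that $E$ is smooth and $g\colon E\to E'$ is an open topological embedding in a smooth manifold, which is a smooth embedding near $C$. Define $\cs(g;C)\in H^3(E,C)$ to be the difference class of the structure of $E$ and the structure pulled back by $g$. Write $\cs(g)=\cs(g;\partial E)$. Equivalently, $\cs(g)$ is the Kirby--Siebenmann class of $E\times I$ rel boundary, with these two structures on the ends. We use two standard facts from obstruction theory.
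\begin{enumerate}
\item[(O1)] The classes are natural under restriction to open subsets, shrinking $C$, diffeomorphisms of $E$, and products with intervals. The class $\cs(g;C)$ vanishes if $g$ is a smooth embedding, and is unchanged if $g$ is followed by a local diffeomorphism.
\item[(O2)] Let $E$ be smooth, let $C\subset D$ be closed, and let $\sigma$ be a smooth structure near $D$ which agrees with that of $E$ near $C$. If $d\in H^3(D,C)$ is the difference class of the two structures, then $\ks(E,D;\sigma)=\delta d$, where $\delta$ is the coboundary of the triple $(E,D,C)$.
\end{enumerate}

Now let $F=\{F_t\colon M\to N\}$ be an isotopy of homeomorphisms of smooth 4-manifolds, stationary for $t$ near $0$ and $1$. Its track is the homeomorphism $\widehat F(x,t)=(F_t(x),t)$. Suppose that $F_0$ and $F_1$ are smooth near a closed subset $Z\supset\partial M$, and put $C=(Z\times\partial I)\cup(\partial M\times I)$. Define
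\[
\kappa(F;Z)\in H^2(Z,\partial M)\cong H^3(Z\times I,C)
\]
to be the restriction of $\cs(\widehat F;C)$. This class depends only on the germ of $\widehat F$ along $Z\times I$. It is additive under concatenation, and it vanishes if the isotopy is smooth near $Z$, in particular if it is stationary there. When $F_0$ and $F_1$ are diffeomorphisms, we write
\[
\KS(F)=\kappa(F;M)\in H^2(M,\partial M).
\]
Then $\kappa(F;Z)=\KS(F)|_Z$ for every $Z$. The definition of $\KS$ also makes sense for pseudo-isotopies, and it is Poincar\'e dual to the invariant of \cite{OPRW}. By naturality and excision, none of these classes is changed by stabilization.

\begin{lemma}\label{lem:coboundary}
In $H^3(M,Z)$ we have $\delta\kappa(F;Z)=\cs(F_0;Z)+\cs(F_1;Z)$.
\end{lemma}

\begin{proof}
Choose a cell structure on $M$ in which $Z$ and $\partial M$ are subcomplexes. Represent $\cs(\widehat F;C)$ by a cellular cocycle $c$ on $M\times I$ which vanishes on $C$. The 2-cochain $b(e)=c(e\times I)$ restricts on $Z$ to a representative of $\kappa(F;Z)$. The cocycle condition for $c$ says that $\delta b=c|_{M\times0}+c|_{M\times1}$.
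\end{proof}

In particular, $\cs(h;Z)$ is invariant under isotopies which are stationary near $Z$. The case $Z=\partial M$ gives the ``if'' direction of Theorem~\ref{thm:homeo}(1).

\subsection{Results from the literature}

\begin{theorem}[{Freedman--Quinn \cite[8.6]{FQ}}]\label{thm:FQ}\leavevmode
\begin{enumerate}
\item Let $E$ be a topological 4-manifold with a smooth structure $\sigma$ near $\partial E$. If $\ks(E,\partial E;\sigma)=0$, then $\sigma$ extends to a smooth structure on $E\#k(S^2\times S^2)$ for some $k$.
\item If a homeomorphism $h\colon M\to N$ of smooth 4-manifolds has $\cs(h)=0$, then some $h_k$ is topologically pseudo-isotopic, rel boundary, to a diffeomorphism.
\end{enumerate}
\end{theorem}

\begin{theorem}[{Perron \cite{Per}, Quinn \cite[Theorem~1.4]{Qui}; see \cite[Section~1.2]{GGHKP}}]\label{thm:PQ}
Let $A$ be a simply connected topological 4-manifold, possibly with boundary. Every homeomorphism of $A\times I$ which is the identity on $(A\times0)\cup(\partial A\times I)$ is isotopic to the identity rel this subset.
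\end{theorem}

\begin{theorem}[{Orson--Powell--Randal-Williams \cite[Theorem~F and Corollary~C]{OPRW}}]\label{thm:OPRW}
Let $M$ be a smooth 4-manifold.
\begin{enumerate}
\item For some $k$, every mod 2 class on $M\#k(S^2\times S^2)$ of degree two, rel boundary, is $\KS(P)$ for a topological pseudo-isotopy $P$ from the identity to a diffeomorphism.
\item If $F$ is a topological isotopy of $M$ from the identity to a diffeomorphism $f$, and $\KS(F)=0$, then $f$ is stably smoothly isotopic to the identity.
\end{enumerate}
\end{theorem}

Part~(2) rests on work of Gabai \cite{Gab} and Galvin--Nonino \cite{GN}. We use it only in the last step of the proof of Theorem~\ref{thm:surfaces}.

To stabilize a diffeomorphism in the sense of \cite{OPRW}, one first isotopes it to fix a ball, and any such isotopy is allowed. Thus, if $f$ is the identity on a ball $B$, then $f$ is \emph{stably smoothly isotopic to the identity} when the following holds: there are $l\ge0$ and a smooth isotopy $\theta$ of $M$, with $\theta_0=\id$ and $\theta_1|_B=\id$, such that $f\#\id$ and $\theta_1\#\id$ are smoothly isotopic on $M\#l(S^2\times S^2)$. Here the sum is formed in $B$. The next lemma will dispose of $\theta$.

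\begin{lemma}\label{lem:push}
Let $\theta$ be as above and let $C\subset M\setminus B$ be closed. Suppose that the loop traced by the center of $B$ under $\theta$ is based homotopic to a loop in $M\setminus C$. Then $\theta_1$ is smoothly isotopic rel $B$ to a diffeomorphism which fixes $C$ pointwise.
\end{lemma}

\begin{proof}
The space of smooth embeddings of $B$ in the interior of a 4-manifold is weakly equivalent to the frame bundle. So the loop $\theta_t|_B$ is homotopic to a loop of embeddings in $M\setminus C$. Extend the latter to an ambient isotopy $\theta'$ supported away from $C$. Restriction of diffeomorphisms to $B$ is a fibration, so $\theta_1$ and $\theta_1'$ are isotopic rel $B$.
\end{proof}

\begin{theorem}[{Galvin \cite[Theorem~1.1]{Gal}}]\label{thm:Galvin}
There is a self-homeomorphism $u$ of $(S^1\times D^3)\#(S^2\times S^2)$ with $\cs(u)\ne0$.
\end{theorem}

Every diffeomorphism of $S^1\times S^2$ extends over $S^1\times D^3$ \cite{LP}, and hence over this connected sum. After composing with a diffeomorphism, we may therefore assume that $u$ is the identity near the boundary.

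The simply connected case of Theorem~\ref{thm:homeo} follows at once from the quoted results.

\begin{lemma}\label{lem:simply-connected}
Let $A$ be a simply connected smooth 4-manifold with nonempty boundary.
\begin{enumerate}
\item If $h\colon A\to A'$ is a homeomorphism to a smooth manifold, then some $h_k$ is isotopic to a diffeomorphism.
\item Every $w\in H^2(A,\partial A)$ is $\KS(F)$ for an isotopy $F$ of some $A_k$ from the identity to a diffeomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we have $H^3(A,\partial A)\cong H_1(A)=0$, so Theorems~\ref{thm:FQ}(2) and~\ref{thm:PQ} apply. For (2), take a pseudo-isotopy $P$ with $\KS(P)=w$ from Theorem~\ref{thm:OPRW}(1). Theorem~\ref{thm:PQ} gives pseudo-isotopies $P_s$ with $P_0=\id$ and $P_1=P$. Their restrictions to $A_k\times1$ form an isotopy $F$. Stacking $P_s$ with the track of $F|_{[s,1]}$ gives an isotopy rel boundary from $\widehat F$ to $P$. Hence $\KS(F)=w$.
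\end{proof}

\section{Smoothing a handle in a stabilization}\label{sec:handles}

The following lemma is the only step in which a map is made smooth inside a manifold with arbitrary fundamental group.

\begin{lemma}[Handle smoothing]\label{lem:handle}
Let $N$ be a smooth 4-manifold with base point $p\in\partial N$, and let $0\le j\le3$. Let $g\colon D^j\times\R^{4-j}\to N$ be an open topological embedding such that $g^{-1}(\partial N)=\partial D^j\times\R^{4-j}$ and $g$ is smooth near this set. Put $K=g(D^j\times D^{4-j})$. Suppose that $N\setminus K$ is connected and contains $p$. If $j=3$, suppose also that $\cs(g)=0$.

Then there are $k$ and an isotopy $\Phi$ of $N_k$ such that $\Phi_0=\id$ and $\Phi_1\circ g$ is smooth near $D^j\times D^{4-j}$.
\end{lemma}

\begin{proof}
Let $U$ be the image of $g$. Choose a compact connected smooth codimension zero submanifold $A\subset U$ which is a neighborhood of $K$ in $N$. For instance, take a component of a regular sublevel set of a proper smooth function $U\to[0,\infty)$.

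\smallskip\noindent\emph{Step 1. Making $A$ simply connected.}
We claim that $\pi_1(A)$ is normally generated by finitely many circles in $\inte A\setminus K$ which are null-homotopic in $U\setminus K$. For $j\le2$, the frontier $g(D^j\times S^{3-j})$ of $K$ is connected, so $\pi_1(A\setminus K)\to\pi_1(A)$ is onto by van Kampen's theorem. For $j=3$, the set $K$ separates $A$, and $\pi_1(A)$ is the free product of the groups of the two sides. If $j\ne2$, the components of $U\setminus K$ are simply connected, and the claim follows. If $j=2$, then $\pi_1(U\setminus K)$ is generated by a meridian of $K$. This meridian lies in $A\setminus K$ and is null-homotopic in $A$. So we can correct each generator of $\pi_1(A)$ by a power of the meridian, and the claim follows again.

Make the circles smooth, embedded and disjoint. In a smooth 4-manifold, homotopic collections of circles are isotopic. So the circles can be moved, in the interior of $U\setminus K$, to trivial circles in disjoint balls. Surgery on them, with suitable framings, therefore changes $N$ into a manifold $N'$ obtained by adding $S^2\times S^2$ summands away from $K$. It changes $A$ into a simply connected smooth submanifold $A'\subset N'$, which is still a neighborhood of $K$.

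\smallskip\noindent\emph{Step 2. A second smooth structure.}
Define a smooth structure $\sigma$ near $K\cup\partial A'$ as follows. Near $K$, push forward the standard structure by $g$. Near $\partial A'$, use the structure of $N'$. These are compatible, since $K\cap\partial A'=g(\partial D^j\times D^{4-j})$. The difference class of $\sigma$ and the structure of $N'$ lies in
\[
H^3(K\cup\partial A',\partial A')\cong H^3(D^j,\partial D^j).
\]
The group is zero for $j\le2$, and for $j=3$ the class is $\cs(g)=0$. By (O2), $\ks(A',K\cup\partial A';\sigma)=0$.

By excision, each component of the closure of $A'\setminus K$ has vanishing Kirby--Siebenmann class rel boundary. Apply Theorem~\ref{thm:FQ}(1) to each component, forming the sums in balls which are smooth in $N'$. We obtain $A''\subset N''$ by adding further summands away from $K$, and $\sigma$ extends to a smooth structure on all of $A''$.

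\smallskip\noindent\emph{Step 3. Comparing the two structures.}
The manifold $A''$ is simply connected, and $\sigma$ agrees with the structure of $N''$ near $\partial A''$. Apply Lemma~\ref{lem:simply-connected}(1) to the identity map $(A'',\sigma)\to A''$, with a base point in $\partial A''\setminus\partial N''$. After adding summands at this point, we obtain an isotopy $\varphi$, rel boundary, from the identity to a diffeomorphism from $\sigma$ to the ambient structure. Extend $\varphi$ by the identity to the whole stabilized manifold $N'''$. Since $g$ is smooth with respect to $\sigma$ near $D^j\times D^{4-j}$, the map $\varphi_1\circ g$ is smooth there.

All the summands were added in $N\setminus K$, which is connected. By the disk theorem we can move them to $p$. That is, there is a diffeomorphism $\psi\colon N'''\to N_k$ which is the identity near $K$. Now $\Phi_t=\psi\varphi_t\psi^{-1}$ is the required isotopy.
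\end{proof}

\begin{remark}\label{rem:existence}
The cases $j\le2$ give another proof of the stable smoothing theorem \cite[Theorem~D]{CK1}, which makes no use of orientability or connectedness of the surface. A locally flat surface $R$ has a normal vector bundle \cite[9.3]{FQ}, whose total space is a smooth manifold. In this manifold, a neighborhood of $R$ is built, relative to the boundary, from successively thinner handles of index $0$, $1$ and $2$. These do not separate $M$. Remove a ball from $M\setminus R$ to provide a base point. Then apply Lemma~\ref{lem:handle} to the handles in turn, each time in the exterior of those already smoothed.
\end{remark}

\section{A local isotopy with nonzero obstruction}\label{sec:local}

Write $D^4=D^2\times D^2$ and $H=D^2\times\frac12D^2$. Choose the base point in $\partial D^4\setminus H$, and identify $W_k$ with $(D^4)_k$. Put $Z_0=H\cup\partial W_k$, so that $H^2(Z_0,\partial W_k)=\Z/2$.

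\begin{lemma}\label{lem:model}
For some $k$, there is an isotopy $L$ of $W_k$ such that $L_0=\id$, the map $L_1$ is the identity near $Z_0$, and $\kappa(L;Z_0)\ne0$.
\end{lemma}

\begin{proof}
The exterior of $H$ in $W_1$ is $(S^1\times D^3)\#(S^2\times S^2)$. Extend the homeomorphism $u$ of Theorem~\ref{thm:Galvin} by the identity over $H$. Then $u$ is the identity near $Z_0$, and $\cs(u;Z_0)\ne0$. By Lemma~\ref{lem:simply-connected}(1), some $u_k$ is isotopic to a diffeomorphism $d$ of $W_{k+1}$. The set $H$ lies in a collar of the boundary of $W_{k+1}$, namely the complement in $D^4$ of the ball where the sum is formed. After a smooth isotopy, $d$ is the identity on this collar.

Thus $d^{-1}u_k$ is the identity near $Z_0$, and there is an isotopy $L$ from $\id$ to $d^{-1}u_k$. By Lemma~\ref{lem:coboundary} and (O1),
\[
\delta\kappa(L;Z_0)=\cs(d^{-1}u_k;Z_0)=\cs(u_k;Z_0)\ne0.\qedhere
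\]
\end{proof}

\begin{remark}
Inserting $u$ near a meridian and trivializing the result in a simply connected region is the device used in \cite{Gal,GOP}. What we add is the observation that the resulting isotopy carries the class $\kappa$, which remains nonzero in \emph{every} ambient manifold, even if the meridian becomes null-homologous. The trace of the core of $H$ under $L$ is a level-preserving version of Lashof's nonsmoothable knot \cite{Las}. Daher and Powell used that knot in a similar way to smooth 3-manifolds in 5-manifolds \cite{DP}.
\end{remark}

Let $V\subset M$ be a domain with complement $Z$. Call a smooth embedding $e\colon D^4\to\inte M$ \emph{adapted} if $e^{-1}(Z)=H$. Collapsing everything in $Z$ outside $e(H)$ gives a map $Z/\partial M\to S^2$, and hence a class $y_e\in H^2(Z,\partial M)$.

\begin{lemma}\label{lem:change}
Let $h\colon M\to N$ be a homeomorphism which is smooth near $Z$, and let $y$ be a sum of classes $y_e$ of adapted embeddings. Then there are $k$ and an isotopy $G$ such that $G_0=h_k$, the map $G_1$ agrees with $h_k$ near $Z$, and $\kappa(G;Z)=y$.
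\end{lemma}

\begin{proof}
By additivity we may assume that $y=y_e$. Shrink $e(D^4)$ towards $e(H)$ so that $h$ is smooth near it. Join the smooth ball $he(D^4)$ to the base point of $N$ by a thin tube in $h(V)$. After stabilization, the ball, the tube and the summands together form a copy of $W_k$ in $N_k$, whose interior meets $h(Z)$ only in $he(H)$. Perform the isotopy $L$ of Lemma~\ref{lem:model} in this copy, extend it by the identity, and put $G_t=L_t\circ h_k$. Since $h$ is smooth near $Z$, naturality and excision give $\kappa(G;Z)=h^*\kappa(L;h(Z))=y_e$.
\end{proof}

\section{Smoothing homeomorphisms: proof of Theorem~\ref{thm:homeo}}\label{sec:homeo}

As explained in Section~\ref{sec:obstructions}, we may assume that $M$ has a base point $p\in\partial M$. Choose a handle decomposition of $M$ with one 0-handle and no 4-handles. We can reduce $M$ to a ball by cutting out tubular neighborhoods of the cocores, in decreasing order of the index of the handles. In this way we remove first some arcs, then some 2-disks, and finally some 3-balls. Each is properly embedded in the manifold that remains when it is removed. We may assume that all the neighborhoods miss $p$, so that each remaining manifold is a domain.

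Let $V$ be the domain which remains after the arcs and 2-disks have been removed, and let $Z$ be its complement. We record two properties.
\begin{enumerate}
\item[(a)] Up to homotopy, $Z$ is obtained from $\partial M$ by attaching 1-cells and 2-cells. So $H^2(Z,\partial M)$ is generated by classes $y_e$, where $e$ is an adapted embedding at the center of a 2-disk.
\item[(b)] The domain $V$ is a 1-handlebody, so $H^2(V,\partial V)\cong H_2(V)=0$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:homeo}(1)]
Suppose that $\cs(h)=0$. Stabilizations and isotopies of $h$ preserve this condition.

We first make $h$ smooth near $Z$. Suppose that $h$ is already smooth near the complement of one of the intermediate domains $V'$, and that the next cocore has dimension $j\le2$. Apply Lemma~\ref{lem:handle} in the smooth manifold $h(V')$, taking $g$ to be the composition of $h$ with an open tubular neighborhood of the cocore. Extend the resulting isotopy $\Phi$ by the identity, and replace $h$ with $\Phi_1\circ h$. Now $h$ is also smooth near a closed tubular neighborhood of the cocore. By induction, $h$ becomes smooth near $Z$.

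Next consider the exact sequence
\begin{equation}\label{eq:triple}
H^2(M,Z)\longrightarrow H^2(M,\partial M)\longrightarrow H^2(Z,\partial M)\xrightarrow{\ \delta\ }H^3(M,Z)\longrightarrow H^3(M,\partial M).
\end{equation}
The last map sends $\cs(h;Z)$ to $\cs(h)=0$, so $\cs(h;Z)=\delta y$ for some $y$. By (a) and Lemma~\ref{lem:change}, after stabilization there is an isotopy $G$ starting at $h$, such that $G_1$ is smooth near $Z$ and $\kappa(G;Z)=y$. Lemma~\ref{lem:coboundary} gives $\cs(G_1;Z)=\cs(h;Z)+\delta y=0$. So we may assume that $\cs(h;Z)=0$.

Now apply Lemma~\ref{lem:handle} to the 3-balls in turn. For each of them, $\cs(g)$ is a restriction of $\cs(h;Z)$. The latter class remains zero throughout, because all further isotopies are stationary near $Z$. So the hypothesis of the lemma holds each time.

At this point $h$ is smooth near the complement of the last domain, which is a stabilized ball. Lemma~\ref{lem:simply-connected}(1), applied to this domain, completes the proof.
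\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homeo}(2)]
By (a) and Lemma~\ref{lem:change}, there is an isotopy $F$ of a stabilization of $M$ such that $F_0=\id$, the map $F_1$ is the identity near $Z$, and $\kappa(F;Z)=x|_Z$. By Lemma~\ref{lem:coboundary} and \eqref{eq:triple}, we have $\cs(F_1;Z)=\delta(x|_Z)=0$. Apply part~(1) to the restriction of $F_1$ to the stabilization of $V$. This lets us continue $F$, by an isotopy stationary near $Z$, until it ends at a diffeomorphism of some $M_k$.

Now $\KS(F)|_Z=\kappa(F;Z)=x|_Z$. So $\KS(F)+x$ is the image of a class
\[
w\in H^2(M_k,Z)=H^2(V_k,\partial V_k)=H^2(W_k,\partial W_k),
\]
where the last equality uses (b). By Lemma~\ref{lem:simply-connected}(2), there is an isotopy $G$, supported in a stabilization of $W_k$, from the identity to a diffeomorphism, with $\KS(G)=w$. The concatenation of $F$ with $\{F_1\circ G_t\}$ has invariant $x$.
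\end{proof}

\section{Smoothing isotopy of surfaces: proofs of Theorem~\ref{thm:surfaces} and Corollary~\ref{cor:bijection}}\label{sec:surfaces}

We begin by making room for the stabilization. For surfaces with boundary, the following lemma is in \cite[Section~4.2]{CK1}.

\begin{lemma}\label{lem:avoid}
Let $\iota_0,\iota_1\colon R\hookrightarrow M$ be topologically isotopic embeddings of a surface, and let $q\in\inte M$ lie on neither image. Then there is an ambient isotopy $F$, stationary near $q$, with $F_0=\id$ and $F_1\iota_0=\iota_1$.
\end{lemma}

\begin{proof}
By isotopy extension \cite{EK}, there is an ambient isotopy $F'$ with $F'_0=\id$ and $F'_1\iota_0=\iota_1$. The path $t\mapsto(F'_t)^{-1}(q)$ has its endpoints outside $\iota_0(R)$. By general position, it is homotopic rel endpoints to a path which misses $\iota_0(R)$. The map $\phi\mapsto\phi^{-1}(q)$, from the group of homeomorphisms of $M$ rel boundary to $\inte M$, is a fiber bundle. Lifting the homotopy, we deform $F'$ rel endpoints so that $q\notin F'_t\iota_0(R)$ for all $t$. The isotopy $F'_t\iota_0$ then misses a ball around $q$. Apply isotopy extension again, in the complement of this ball.
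\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
Let $\iota_0,\iota_1\colon R\hookrightarrow M$ be the given smooth embeddings, and let $q$ be the point at which we wish to stabilize. Take $F$ from Lemma~\ref{lem:avoid}. Remove from $M$ a small open ball around $q$, near which $F$ is stationary, and put the base point on the new boundary sphere. It suffices to find a smooth isotopy from $\iota_0$ to $\iota_1$ in some $M_k$. We will repeatedly stabilize and continue the isotopy $F$, always preserving the conditions
\[
F_0=\id,\qquad F_1\iota_0=\iota_1.
\]

\smallskip\noindent\emph{Step 1. Smoothing $F_1$ near the surface.}
The map $F_1$ carries a smooth tubular neighborhood of $\iota_0(R)$ to a topological normal bundle of $\iota_1(R)$. Normal bundles are unique up to ambient isotopy fixing the surface \cite[9.3]{FQ}, and a continuous isomorphism of smooth vector bundles is homotopic, through isomorphisms, to a smooth one. So we can continue $F$ until $F_1$ is smooth near a closed tubular neighborhood $\nu$ of $\iota_0(R)$; see also \cite[Lemma~5.3]{Gal}. The exterior $V$ of $\nu$ is a domain, with complement $Z=\nu\cup\partial M$.

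\smallskip\noindent\emph{Step 2. Killing $\kappa$.}
The group $H^2(Z,\partial M)\cong H^2(R,\partial R)$ has one $\Z/2$ summand for each component of $R$. The generator of that summand is $y_e$, where $e$ is a slight thickening of the part of $\nu$ over a small disk in the component. So Lemma~\ref{lem:change} applies to $h=F_1$ and $y=\kappa(F;Z)$. Concatenating $F$ with the isotopy that it provides, we arrange that
\[
\kappa(F;Z)=0.
\]
This does not change $F_1$ near $Z$.

\smallskip\noindent\emph{Step 3. Smoothing $F_1$ on the exterior.}
By Lemma~\ref{lem:coboundary}, $\cs(F_1;Z)=0$. Apply Theorem~\ref{thm:homeo}(1) to the restriction of $F_1$ to the stabilized exterior. We can thus continue $F$, by an isotopy stationary near $Z$, until $F_1$ is a diffeomorphism of some $M_k$.

\smallskip\noindent\emph{Step 4. Killing $\KS$.}
We have $\KS(F)|_Z=\kappa(F;Z)=0$. By \eqref{eq:triple}, $\KS(F)$ is the image of a class $w\in H^2(V_k,\partial V_k)$. Theorem~\ref{thm:homeo}(2) gives an isotopy $G$ of a stabilization of $V_k$, from the identity to a diffeomorphism, with $\KS(G)=w$. Extend $G$ by the identity over $Z$, and continue $F$ by $\{F_1\circ G_t\}$. Now $F$ is a topological isotopy from the identity to a diffeomorphism $f$, with $f\iota_0=\iota_1$ and $\KS(F)=0$.

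\smallskip\noindent\emph{Step 5. The smooth isotopy.}
Let $B$ be a small ball near the base point on which $f$ is the identity. By Theorem~\ref{thm:OPRW}(2), after further stabilization in $B$, the map $f\#\id$ is smoothly isotopic to $\theta_1\#\id$, with $\theta$ as in Lemma~\ref{lem:push}. Every loop can be moved off $\iota_0(R)$. So by that lemma we may assume that $\theta_1\iota_0=\iota_0$. Composing the isotopy with $\iota_0$ gives a smooth isotopy from $\iota_1$ to $\iota_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bijection}]
Let $M^\circ$ be $M$ with an open ball removed, based on the new boundary sphere. Isotopy classes of embeddings of $R$ in $M\#k(S^2\times S^2)$ are the same as those in $M^\circ_k$. This follows from general position in the smooth category, and from Lemma~\ref{lem:avoid} in the topological category. The direct systems in the statement are induced by the inclusions $M^\circ_k\subset M^\circ_{k+1}$. The map is surjective by \cite[Theorem~D]{CK1}, or by Remark~\ref{rem:existence}. It is injective by Theorem~\ref{thm:surfaces}, applied to the manifolds $M\#k(S^2\times S^2)$.
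\end{proof}

\begin{remark}
Homeomorphisms of surfaces are isotopic to diffeomorphisms. So both results hold equally for unparametrized surfaces.
\end{remark}

\section{Applications to 3-manifolds and diffeomorphisms: proof of Theorem~\ref{thm:counterexample}}\label{sec:counterexample}

For a surface, Step~2 above removes $\kappa$ by a loop of embeddings. We will show that no such loop exists for the 3-manifold $Y$. The obstruction comes from Rokhlin's theorem, together with a signature argument of Novikov \cite{Nov} which we spell out in the case that we need.

\begin{lemma}\label{lem:Novikov}
Let $P=(S^1\times S^3)\#r(S^2\times S^2)$, and let $h$ be an orientation preserving homeomorphism of $P$ which induces the identity on $\pi_1(P)$. Suppose that some lift $\widetilde h$ to the universal cover $\widetilde P$ induces the identity on $H_2(\widetilde P;\Q)$. Then $\cs(h)=0$.
\end{lemma}

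\begin{proof}
Let $T$ be the mapping torus of $h$. Since $\widetilde h$ commutes with the deck transformations, its mapping torus $\widetilde T$ is an infinite cyclic cover of $T$. Choose a map $T\to S^1$ which induces this cover, and make it transverse to a point \cite[9.5]{FQ}. The preimage is a closed oriented bicollared topological 4-manifold $Q$, possibly disconnected. It lifts to $\widetilde T$, and cuts $\widetilde T$ into two parts $T_+$ and $T_-$.

The Kirby--Siebenmann class of $T$ is the image of $\cs(h)$ under the map $H^3(P)\to H^4(T)$ in the Wang sequence. The class $[Q]$ meets the fiber $P$ in $[\pt\times S^3]$, which generates $H_3(P)$. Therefore
\[
\ks(Q)=\langle\ks(T),[Q]\rangle=\langle\cs(h),[\pt\times S^3]\rangle.
\]
Since $\widetilde P$ is simply connected, $H^2(\widetilde T)\to H^2(\widetilde P)$ is injective. Since $\widetilde P$ is spin, it follows that $\widetilde T$ is spin, and hence so is $Q$. Thus $\ks(Q)\equiv\sign(Q)/8\pmod2$ \cite[10.2B]{FQ}. It remains to show that $\sign(Q)=0$.

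We use rational coefficients for the rest of the proof. In the Wang sequence of $\widetilde T$, the map $H_2(\widetilde P)\to H_2(\widetilde T)$ is onto because $H_1(\widetilde P)=0$. The map $H_3(\widetilde T)\to H_2(\widetilde P)$, which is intersection with the fiber, is onto because $\widetilde h_*=\id$. The intersection form of $\widetilde P$ is a direct sum of hyperbolic planes. Consequently,
\begin{equation}\label{eq:nondegenerate}
\text{every nonzero class in $H_2(\widetilde T)$ has nonzero intersection with some class in $H_3(\widetilde T)$.}
\end{equation}

Let $K_\pm$ be the kernel of $H_2(Q)\to H_2(T_\pm)$. Each $K_\pm$ is isotropic, since its elements bound in $T_\pm$. By the Mayer--Vietoris sequence, $J=K_+\cap K_-$ is the image of the map $H_3(\widetilde T)\to H_2(Q)$ given by intersection with $Q$, and $K_++K_-$ is the kernel of $H_2(Q)\to H_2(\widetilde T)$. A class in $H_2(Q)$ is orthogonal to $J$ exactly when its image in $H_2(\widetilde T)$ has zero intersection with all of $H_3(\widetilde T)$. So \eqref{eq:nondegenerate} gives $J^\perp=K_++K_-$. The nonsingular form on $J^\perp/J$ has the same signature as $Q$, and it is the sum of the two isotropic subspaces $K_\pm/J$. Its signature is therefore zero.
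\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counterexample}]
Write $T^2\times S^2=S^1\times S^1\times S^2$, with $Y=S^1\times1\times S^2$ and $S=1\times1\times S^2$. All connected sums will be formed in a ball which misses both $Y$ and $1\times S^1\times S^2$. Apply Theorem~\ref{thm:homeo}(2) to a class which is nonzero on $[S]$. We obtain $k\ge1$ and a topological isotopy $F$ of $X$ from the identity to a diffeomorphism $f$, stationary on a ball $B$, such that
\begin{equation}\label{eq:one}
\langle\KS(F),[S]\rangle=1.
\end{equation}

\smallskip\noindent\emph{Proof of} (1).
Suppose that $f(Y)$ is smoothly isotopic to $Y$ in $X'=X\#l(S^2\times S^2)$. Extend $F$ to $X'$, and continue it by a smooth ambient isotopy so that $F_1(Y)=Y$. Equation~\eqref{eq:one} still holds.

Let $\widehat X$ be the infinite cyclic cover of $X'$ which unwraps the second circle. It is obtained from $S^1\times\R\times S^2$ by adding $k+l$ summands between each consecutive pair of the submanifolds $Y_i=S^1\times i\times S^2$, $i\in\Z$. Write $\widehat X[a,b]$ for the compact region between $Y_a$ and $Y_b$.

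Lift $F$ to $\widehat X$, starting at the identity. The lifted isotopy carries $Y_0$ to some $Y_m$. By isotopy extension \cite{EK}, there is a compactly supported isotopy $G$ of $\widehat X$, with $G_0=\id$, which agrees with the lift near $Y_0$. Choose $n>|m|$ so that the support lies in the interior of $\widehat X[-n,n]$. Then $G_1$ maps $\widehat X[0,n]$ onto $\widehat X[m,n]$. Comparing second Betti numbers gives $m=0$. Thus $G_1$ restricts to a homeomorphism $h$ of $V=\widehat X[0,n]$, which is smooth near $\partial V$.

Apply Lemma~\ref{lem:coboundary} in $\widehat X[-n,n]$ with $Z=Y_{-n}\cup Y_0\cup Y_n$, and evaluate on the relative cycle $\Sigma=1\times[0,n]\times S^2$. The boundary of $\Sigma$ consists of a lift of $S$ in $Y_0$ and a lift of $S$ in $Y_n$. The class $\kappa(G;Z)$ takes the value $1$ on the first, by \eqref{eq:one} and (O1), and the value $0$ on the second. Hence
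\[
\langle\cs(h),[\Sigma]\rangle=1.
\]
Cap off both boundary components of $V$ with $S^1\times D^3$, in the standard way. The result is $P=(S^1\times S^3)\#n(k+l)(S^2\times S^2)$, and $\Sigma$ closes up to $\pt\times S^3$. By \cite{LP}, $h$ extends smoothly over the caps. The extension, which we also call $h$, satisfies $\cs(h)\ne0$.

On the other hand, $h$ satisfies the hypotheses of Lemma~\ref{lem:Novikov}. It preserves orientation, and it induces the identity on $\pi_1(P)=\pi_1(V)=\pi_1(\widehat X)$. Lift $G$, starting at the identity, to the universal cover $\widetilde X$ of $\widehat X$. The final map acts trivially on $H_2(\widetilde X;\Q)$, and restricts to a lift of $h|_V$ on the preimage $\widetilde V$ of $V$. This extends to a lift $\widetilde h$ on $\widetilde P$. The group $H_2(\widetilde V;\Q)$ has a basis consisting of the $S^2$ factor and the spheres in the lifted summands. So it injects into $H_2(\widetilde X;\Q)$ and surjects onto $H_2(\widetilde P;\Q)$. It follows that $\widetilde h$ acts trivially on $H_2(\widetilde P;\Q)$. Lemma~\ref{lem:Novikov} now gives $\cs(h)=0$, a contradiction.

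\smallskip\noindent\emph{Proof of} (2).
Suppose that $f\#\id$ is smoothly isotopic to $\theta_1\#\id$ on $X'=X\#l(S^2\times S^2)$, with $\theta$ as in Lemma~\ref{lem:push}. If $l=0$, then $f$ is smoothly isotopic to the identity, contrary to (1). So let $l\ge1$, and let $\gamma\in\pi=\pi_1(X)=\Z^2$ be the loop traced by $B$.

We have $\pi_2(X')=\pi_2(X)\oplus\Z[\pi]^{2l}$, which we view as the second integral homology of the universal cover. Lifting $\theta$, we obtain a lift of $\theta_1\#\id$ which acts as the identity on the first summand and as multiplication by $\gamma^{\pm1}$ on the second. But $\theta_1\#\id$ is homotopic to the identity, because $f\#\id$ is. So this lift acts on both summands as a single element of $\pi$. Since $k,l\ge1$, the group $\pi$ acts faithfully on each summand. Therefore $\gamma=1$.

By Lemma~\ref{lem:push}, we may now assume that $\theta_1$ fixes $Y$. Then $f(Y)$ is smoothly isotopic to $Y$ in $X'$, which contradicts~(1).
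\end{proof}

\end{document}
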